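# BOSTON'S CONJECTURE IN CHARACTERISTIC TWO

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that a continuous, finitely ramified Galois representation of a number field, unramified above 2, has finite image if its coefficients lie in a complete Noetherian local ring of characteristic 2 with finite residue field. There is no hypothesis on the number field, the dimension, the residual representation or complex conjugation. It follows that, for $p=2$, Boston's generalization of the unramified Fontaine-Mazur conjecture is equivalent to the original conjecture.

## 0. Introduction.

The first infinite class field towers, found by Golod and Shafarevich [16], were 2-extensions of quadratic fields. The main expectation about such towers is that their Galois groups have no infinite linear quotients. Let $K$ be a number field and $S$ a finite set of primes of $K$, none above $p$. Write $G_{K,S}$ for the Galois group of the maximal extension unramified outside $S$ and infinity.

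**Conjecture 1.** (Fontaine, Mazur [13]) Continuous homomorphisms $G_{K,S}\to GL_n(\mathbf Z_p)$ have finite image.

**Conjecture 2.** (Boston [5]) The same holds with $\mathbf Z_p$ replaced by any complete Noetherian local ring with finite residue field of characteristic $p$.

The main new case in Conjecture 2 is $\mathbf F_q[[t]]$. It is the analogue for number fields of de Jong's conjecture [10], [14]. Allen and Calegari [1] treated it over totally real fields, for $p$ odd, under irreducibility hypotheses on the residual representation. Luo [21] removed those hypotheses for odd two-dimensional representations over $\mathbf Q$, again for $p$ odd. Representations of a $p$-class tower group are residually trivial, and for $p=2$ complex conjugation may act trivially as well.

We settle this case completely for $p=2$. We do not prove Conjecture 1, and we make no claim for odd $p$.

As in [1], the contradiction comes from the finiteness of Hida's Hecke algebra over weight space. However, we use no 2-adic automorphy lifting theorem. Given a counterexample $r$, we find an automorphic representation $x$ with the same reduction. We then join $r$ to $x$ by a family over $(\mathcal O/\varpi^j)[[t]]$, for arbitrarily large $j$, using a bounded number of auxiliary primes. A Jacobian determinant carries the eigenform along the family from $x$ to $r$.

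Two ideas are borrowed. The use of constants that depend only on the image of a representation, and so survive base change, is due to Thorne [27]. Correcting a lift a bounded number of steps back comes from Fakhruddin, Khare and Patrikis [12]; see also [11]. Other debts are noted where they occur.

## 1. The Main Theorem.

**Theorem 1.** Let $K$ be a number field, $E$ a local field of characteristic 2, and $\rho:G_K\to GL_n(E)$ a continuous, semisimple, finitely ramified representation. If the inertia groups above 2 have torsion image, then $\rho$ has finite image.

**Theorem 2.** Suppose that $S$ contains no prime above 2. Let $R$ be a complete Noetherian local ring with finite residue field of characteristic 2, and let $\rho:G_{K,S}\to GL_n(R)$ be continuous.

(i) The universal pseudodeformation ring of $\bar\rho$ is finite over $\mathbf Z_2$.

(ii) The image of $\rho$ is 2-adic analytic, and it is finite if 2 is nilpotent in $R$.

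(iii) For $p=2$ and each $(K,S)$, Conjectures 1 and 2 are equivalent.

*Proof of Theorem 2 from Theorem 1.* Pseudorepresentations are determinants in the sense of [8]. The ring $P$ in (i) is Noetherian and is topologically generated, over the Witt vectors, by coefficients of characteristic polynomials. Its universal Cayley-Hamilton algebra $\mathcal E$ is finite over $P$, and $G_{K,S}\to\mathcal E^\times$ is continuous [28, §3].

If $P/2P$ were infinite, it would have a continuous map to some $\mathbf F_q[[t]]$ with infinite image. This map comes from a continuous semisimple representation over a finite extension of $\mathbf F_q((t))$. By Theorem 1 its characteristic polynomials have constant coefficients, a contradiction. This proves (i).

So $\mathcal E$ is a finite $\mathbf Z_2$-algebra, and $\rho$ factors through a homomorphism $\mathcal E\to M_n(R)$. This gives (ii). For (iii), apply Conjecture 1 to the action of $G_{K,S}$ on $\mathcal E$ modulo torsion. ∎

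*Example.* No open subgroup of the Galois group of a 2-class field tower has an infinite quotient that is linear over $\mathbf F_q[[t]]$. In particular the just-infinite pro-2 groups of type III in [5] never occur.

The proof of Theorem 1 occupies Sections 2 to 5. We assume throughout that it is false.

## 2. Polarized Representations.

Let $F$ be a CM field containing $i$, with maximal totally real subfield $F^+$, and let $c$ be a complex conjugation. Let $\varepsilon$ be the 2-adic cyclotomic character, and put $F_\infty=F(\mu_{2^\infty})$. The dimension $N$ will be a power of 2, at least 8.

**Definition.** A *polarized representation* over a ring $A$ is a continuous action of $G_F$ on $A^N$, together with a perfect symmetric bilinear form satisfying
$$\langle gv,\,cgc\,w\rangle=\varepsilon(g)^{1-N}\langle v,w\rangle .$$

Equivalently [9, §2.1], it is a homomorphism from $G_{F^+}$ to $\mathcal G(A)=(GL_N\times GL_1)(A)\rtimes\mathbf Z/2$, with multiplier $\varepsilon^{1-N}$, which induces $\mathrm{Gal}(F/F^+)\cong\mathbf Z/2$. Each complex conjugation gives a symmetric matrix, so there is never an obstruction to lifting at a real place.

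A *base change* replaces $F^+$ by a finite totally real extension $L^+$, and $F$ by $FL^+$. It is *harmless* if it preserves the joint image of $\varepsilon$ and the representations under discussion. These images are finitely generated and virtually pro-2. By the Frattini argument, harmlessness therefore follows from linear disjointness from one finite extension.

We use the following results.

**(BC)** [9, Lemma 4.1.2]. There are solvable harmless base changes with prescribed Galois completions at finitely many finite places.

**(MB)** Moret-Bailly's theorem [17, Proposition 2.1]. Let $X/F^+$ be smooth and geometrically connected. At finitely many places $v$, including the real ones, choose a nonempty open subset of $X(F_v^+)$. Then $X$ has a point lying in these sets over a finite extension in which these places split completely. At finite places one may instead choose a nonempty Galois-stable open subset of $X(\overline{F_v^+})$, with no splitting asserted.

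**Lemma 1.** After a finite extension of coefficients, a polarized representation over a local field of residue characteristic 2 has a stable self-dual lattice whose reduction, as a polarized representation over $\overline{\mathbf F}_2$, depends only on the semisimplified residual representation of $G_F$. If the latter has a repeated constituent, this reduction has a nonzero totally isotropic submodule.

*Proof.* Take a stable lattice $\bigoplus\mathcal Oe_i$ with dual $\bigoplus\varpi^{a_i}\mathcal Oe_i$. Their midpoint $\bigoplus\varpi^{a_i/2}\mathcal Oe_i$ is stable and self-dual.

Suppose its reduction has a simple totally isotropic submodule $U$. Lift a basis adapted to $U\subset U^\perp$, and scale its three parts by $\varpi^{-1/4}$, $1$ and $\varpi^{1/4}$, where $\varpi$ is now a uniformizer of the enlarged ring. The new lattice is stable and self-dual. Its reduction is the orthogonal sum of $U^\perp/U$ and the hyperbolic module $U\oplus U^{c\vee}$.

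Repeating this, we reach a sum of hyperbolic modules and a module with no totally isotropic submodule. The latter is an orthogonal sum of simple modules. Over $\overline{\mathbf F}_2$ each of these has a unique form up to isomorphism. No two are isomorphic, since the diagonal would be isotropic. Both assertions follow. ∎

**Proposition 1.** For some $F$ and some finite field $k$ of characteristic 2, there is a finitely ramified polarized representation $r$ over $k[[t]]$ with the following properties, all preserved by base change.

(R1) Every open subgroup of $G_F$ acts absolutely irreducibly on $k((t))^N$, and $r(G_{F_\infty})$ is open in $r(G_F)$.

(R2) Inertia at odd primes has finite image. At primes above 2, an open subgroup of the decomposition group is triangularizable, with unipotent inertia.

(R3) The reduction $\bar r$ has a nonzero totally isotropic submodule.

*Proof.* Induce a counterexample $\rho$ to $\mathbf Q$, and let $\Gamma$ be the image. Inertia at odd primes is quasi-unipotent, and so has finite image in characteristic 2. Thus all inertia groups in $\Gamma$ are torsion. By finite generation and finiteness of class numbers, every open subgroup of $\Gamma$ has finite abelianization.

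The identity component of the Zariski closure of $\Gamma$ is therefore not solvable. Let $\mathbf H\ne1$ be its adjoint semisimple quotient. Conjugation gives $\Gamma\to\mathrm{Aut}(\mathbf H)$.

Let $\delta$ be the sum of the positive roots, and let $V$ be the simple $\mathbf H$-module of highest weight $(2^s-1)\delta$. This is a Frobenius twist of a Steinberg module. It is self-dual, and its dimension $N$ is a power of 2 that grows with $s$. It extends to $\mathrm{Aut}(\mathbf H)$, by letting the pinned automorphisms fix a highest weight vector.

The invariant form $(\ ,\ )$ on $V$ is unique up to scalars, and so is symmetric in characteristic 2. The group $\mathrm{Aut}(\mathbf H)$ scales it by a character of odd order, which we kill by a totally real extension $F^+/\mathbf Q$. Put $F=F^+(i)$ and $\langle v,w\rangle=(v,cw)$, and take the lattice of Lemma 1.

Property (R1) follows from Zariski density and the finiteness of abelianizations. In a pro-2 linear group in characteristic 2, torsion elements are unipotent. A group with a unipotent normal subgroup and procyclic quotient is triangularizable over a finite extension, which gives (R2). Finally, the semisimplified reduction factors through a finite group independent of $s$. So it has a repeated constituent for large $s$, which gives (R3). ∎

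## 3. An Automorphic Point.

Fix an isomorphism $\overline{\mathbf Q}_2\cong\mathbf C$. A representation of $G_F$ is *automorphic* if it is attached to a regular algebraic, conjugate self-dual, cuspidal representation $\pi$ of $GL_N$. It is then polarized [4], and lies in a pure compatible system satisfying local-global compatibility [3], [7]. We call it *ordinarily automorphic* if $\pi$ is ordinary [15].

**(PT)** Patrikis and Taylor [24, Theorem 2.1]. A pure, regular, totally odd, polarized weakly compatible system becomes a sum of automorphic systems over a CM extension. The extension can be taken linearly disjoint from any given finite extension.

We also use definite unitary groups [9, §3.3], [20]. Suppose that $F/F^+$ is unramified at finite places, and let $D$ be a set of zero or two split places. Since $4\mid N$, there is a unitary group that is compact at infinity, is given by division algebras at $D$, and is quasi-split elsewhere. Its eigenforms have Galois representations. Any $\pi$ as above that is unramified at inert places and square-integrable at $D$ descends to it.

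Let $\mathrm{Iw}(b)$ be the group of matrices over a 2-adic integer ring that are upper unipotent modulo $2^b$. It is torsion-free for large $b$. With this level at 2, all arithmetic stabilizers are trivial.

**Proposition 2.** After a base change, there is a polarized representation $x$ over the integers $\mathcal O$ of a 2-adic field such that:

(X1) $x$ is ordinarily automorphic and unramified away from 2;

(X2) $x$ and $r$ have the same semisimplified reduction on $G_F$;

(X3) $x|_{G_{F_\infty}}$ is absolutely irreducible;

(X4) at each $w\mid2$, $x$ is triangular with diagonal characters $\chi_1,\dots,\chi_N$, and the vectors of labelled Hodge-Tate weights of $\chi_1,\dots,\chi_N,\varepsilon$ are linearly independent.

*Proof.* Steps (b) to (e) follow the method of [17], [2], [25].

(a) *Real places.* Let $U$ be as in (R3), and let $\mathfrak u$ be the space of endomorphisms of $k^N$ with image in $U$ that kill $U^\perp$. It is a $G_{F^+}$-module of square zero, so we may multiply $\bar r$ by $1+z$ for any cocycle $z$ with values in $\mathfrak u$.

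At a real place, local cocycles add an arbitrary symmetric element of $U\otimes U$ to the symmetric matrix of complex conjugation. Also, $H^1(F^+,\mathfrak u)$ surjects onto the sum of the $H^1$ at the real places. We therefore obtain $\bar r'$, with the same semisimplification as $\bar r$, whose forms at all real places are non-alternating. Over $k$, all perfect non-alternating symmetric forms of rank $N$ are isomorphic.

(b) *The Dwork family.* Enlarge $k$ so that $M=|k|-1$ is large in terms of $N$, and assume $\mu_M\subset F$. Put
$$\beta=\{1,2,\dots,N-1,\,-N(N-1)/2\}\subset\mathbf Z/M .$$
The elements of $\beta$ sum to zero, and $a\beta=\beta$ only for $a=1$.

Consider the hypersurfaces $\sum_{i=1}^M X_i^M=Mz\prod X_i$, for $z^M\neq 1$. The residues outside $\beta$, together with $N$ more zeros, are the exponents of a character of their group of diagonal symmetries. Let $V_z$ be its eigenspace in $H^{M-2}$ with coefficients in $W(k)$.

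By [19] (see also [2, §4]), $V$ has rank $N$ and is the pullback under $z\mapsto z^M$ of a hypergeometric local system. The monodromy $u$ of that system at $\infty$ is regular unipotent. Its monodromy $u_0$ at $0$ has eigenvalues $\zeta^a$ for $a\in\beta$, where $\zeta$ is a primitive $M$th root of unity. Its monodromy at 1 is a transvection. Regular unipotence implies that the Hodge weights of $V_z$, for every embedding, are $N$ consecutive integers.

For $z\in F^+$, complex conjugation exchanges $V_z$ with its dual eigenspace. The cup product is alternating, and $c$ multiplies it by $-1$. So $v\cup cw$ is a perfect symmetric form on $V_z$, with multiplier $\varepsilon^{2-M}$.

(c) *Monodromy modulo 2.* Let $H\subset SL_N(k)$ be generated by $u$ and $u_0$. These have no common eigenvalue, so $H$ is irreducible and $u$ is still regular. The quotient of $H$ by its transvections is generated by $u$, of 2-power order, and also by $u_0$, of odd order. It is therefore trivial, and $H$ is also the monodromy group on the $z$-line.

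By Kantor [18], an irreducible group generated by transvections, in characteristic 2 and dimension at least 8, is of one of three kinds: a special linear, unitary, symplectic or orthogonal group over a subfield; a symmetric group; or a monomial group.

Since $\beta$ has trivial stabilizer, $H$ is not defined over a proper subfield. Since also $-1$ is not a power of 2 modulo $M$, it preserves no bilinear or Hermitian form. This excludes the symmetric groups too.

If $H$ were monomial, $u$ would give an $N$-cycle and $u_0$ would have a cycle of length $l\ge N/2$. Two elements of $\beta$ would then differ by $M/l$, which is impossible for large $M$. So $H=SL_N(k)$. This group surjects onto $PGL_N(k)$, because $N$ is a power of 2.

(d) *Real points.* Let $X/F^+$ be the cover of the $z$-line that parametrizes projective isomorphisms of polarized representations between $V_z/2$ and $\bar r'$. It is geometrically connected by (c).

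Fix a real place. The complex conjugations for $z\gg0$ and for $z\ll0$ differ by the loop $\gamma$ around $\infty$. So the two symmetric forms are $\langle v,w\rangle$ and $\langle v,\gamma w\rangle$, and $\gamma$ is self-adjoint. If both forms were alternating, we would have $\langle\gamma^av,\gamma^{a'}v\rangle=0$ for all $a,a'$ and $v$. This is impossible, because $\gamma=u^M$ has a cyclic vector. By (a), $X$ has a real point.

(e) *Automorphy.* Apply (MB) to $X$, requiring $z$ to have negative valuation above 2 and above two odd primes not dividing $M$. At these primes, the members of the compatible system $V_z$ of other residue characteristic have regular unipotent inertia. They are therefore irreducible, since the determinant of a proper subrepresentation would have the wrong weight.

By (PT), the system becomes automorphic up to twist. Twist it by an algebraic Hecke character so that it has weights $0,\dots,N-1$ and multiplier $\varepsilon^{1-N}$. Then twist by a conjugate self-dual character of odd order so that its reduction is $\bar r'$. The resulting $\pi_0$ has weight zero and is a twist of Steinberg at the chosen primes. Hence it is ordinary [15, §5].

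(f) *Changing the level and weight.* We use the base change device of [26]. After a solvable base change we may assume the following.

- $F/F^+$ is unramified at finite places, and is split above 2 and at the set $T$ of odd places where $\pi_0$ ramifies.
- At the places of $T$, $\pi_0$ has Iwahori-fixed vectors and $q_v\equiv1\pmod N$.
- The primes above 2 have local degree greater than $N$ and are totally ramified in $F_\infty/F$.

Take for $D\subset T$ two Steinberg places, and descend $\pi_0$. Use level $\mathrm{Iw}(b)$ at 2, the units of the maximal order at $D$, and Iwahori level at $T\setminus D$.

Define a character of 2-power order of the level group. At $D$, take a character of $\mathbf F_{q_v^N}^\times$ with $N$ distinct conjugates. At $T\setminus D$, take $N$ distinct characters of $\mathbf F_{q_v}^\times$. Choose also a dominant weight general enough to give (X4).

Stabilizers are trivial, so reduction of forms modulo $\varpi$ is exact. The ordinary forms modulo $\varpi$ depend neither on this character nor on the weight [15, §2]. So there is an ordinary eigenform, with this character and weight, congruent to $\pi_0$.

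Its base change is supercuspidal at $D$, and so cuspidal. Its Galois representation $x$ is irreducible and has finite inertia at all odd primes.

If (X3) failed, we would have $x\cong x\otimes\eta$ for a nontrivial character $\eta$ of $\mathrm{Gal}(F_\infty/F)$ of finite order. The $\chi_i$ have distinct weights, so $\eta$ would be trivial locally at 2. This contradicts total ramification. Finally, (BC) removes the ramification at odd primes. ∎

## 4. Joining the Two Points.

From now on all base changes are harmless. We may assume that $r$ and $x$ are unramified away from 2 and triangularizable above 2, and that $r$ has unipotent inertia there. By Lemma 1 we may assume that they have the same residue field $k$ and the same polarized reduction.

Put $B=\mathcal O[[t]]$, with maximal ideal $\mathfrak m=(\varpi,t)$. Since $B/\varpi t=k[[t]]\times_k\mathcal O$, the pair $(r,x)$ is a polarized representation $\rho_0$ over $B/\varpi t$.

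Let $\Sigma$ consist of one prime of $F$ above each 2-adic prime of $F^+$. After a base change we use the primes above $\Sigma$.

**Lemma 2.** After a base change, for each $w\in\Sigma$, the restriction of $\rho_0$ to $G_{F_w}$ lifts to some $\rho_w:G_{F_w}\to GL_N(B)$ that is upper triangular in some basis over $\mathrm{Frac}\,B$. Its diagonal characters $\psi_i:G_{F_w}\to B^\times$ are unramified modulo $\varpi$ and equal to $\chi_i$ modulo $t$.

*Proof.* By (BC) we may freely enlarge $L=F_w$. Choose $g_r\in GL_N(B)$ and $g_x\in GL_N(\mathcal O)$ such that $b_r=g_r^{-1}rg_r$ and $b_x=g_x^{-1}xg_x$ are upper triangular. Put
$$g=tg_r+\varpi g_x,\qquad\Delta=\det g .$$
Up to units, $\Delta$ is $t^N$ modulo $\varpi$ and $\varpi^N$ modulo $t$.

Enlarge $L$ so that $b_r\equiv1\bmod t^{N+1}$ and $b_x\equiv1\bmod\varpi^{N+1}$. Then $(b_r-1)/\Delta$ and $(b_x-1)/\Delta$ glue to a function $Y$ over $B/\varpi t$. The function $b_0=1+\Delta Y$ is a homomorphism modulo each of $\varpi$, $t$ and $\Delta$, and hence modulo $\varpi t\Delta$. It suffices to lift $b_0$ to an upper triangular homomorphism $b$ over $B$. Indeed $b\equiv1\bmod\Delta$, so $\rho_w=gbg^{-1}$ is integral, and it lifts $\rho_0$.

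Let $Z$ be the image of $G_L$ under the $\chi_i$, $\varepsilon$ and the unramified $\mathbf Z_2$-character. We may assume that $Z$ is a free $\mathbf Z_2$-module and that $[L:\mathbf Q_2]>2N+2$. Extend $G_L\to Z$ to a surjection onto $Z\times\mathbf Z_2^N$.

The diagonal characters of $b_0$ factor through $Z$. Lift them to characters $\psi_i$ of $Z\times\mathbf Z_2^N$, where $\psi_i$ takes the value $1+\varpi t\Delta$ on the $i$th basis vector of $\mathbf Z_2^N$ and 1 on the others.

Lifting $b_0$ one superdiagonal at a time meets finitely many obstructions. They lie in the groups
$$H^2(L,B(\psi_i/\psi_l))=B/\mathfrak c\qquad(i\ne l),$$
where $\mathfrak c$ is generated by the values of $\psi_i\psi_l^{-1}\varepsilon^{-1}-1$. The ideal $\mathfrak c$ contains $\varpi t\Delta$. Modulo $t$ it contains a nonzero element of $\mathcal O$ by (X4), and modulo $\Delta$ it does so because $\varepsilon\ne1$. So $\mathfrak c$ contains a power of 2.

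Since $\dim H^1(L,\mathbf F_2)>2N+2$, some quadratic extension $L'/L$ has $G_{L'}$ still surjecting onto $Z\times\mathbf Z_2^N$. Corestriction then identifies the two groups $H^2$, and restriction is multiplication by 2. Repeating this kills each obstruction. ∎

**Definition.** Let $J\subset\varpi tB$ be an ideal. A polarized lift of $\rho_0$ to $B/J$ is *admissible* if it is unramified at odd primes and is conjugate to $\rho_w\bmod J$ at each $w\in\Sigma$.

Let $Q$ be a finite set of odd primes of $F^+$ that split in $F$. For $v\in Q$, choose a Frobenius lift $\phi_v$ and a generator $\tau_v$ of tame inertia in $G_F$. A *$Q$-admissible* lift $\rho$ is allowed in addition to be tamely ramified at each $v\in Q$, with
$$\rho(\tau_v)=1+y_v\,\rho(\phi_v),\qquad y_v\in\varpi tB .$$

**Lemma 3.** Let $\rho$ be admissible over $B/J$, and let $J'\subset J$ have finite index. After a base change, $\rho$ has an admissible lift $\rho'$ over $B/J'$ with $\rho'(G_{F_\infty})\supset1+M_N(J/J')$.

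*Proof.* Let $\Gamma$ be the image of $(\rho,\varepsilon)$. Let $\Gamma'$ be the group of all lifts of its elements to $\mathcal G(B/J')\times\mathbf Z_2^\times$ with the correct multiplier. It is an extension of $\Gamma$ by the finite group $C=1+M_N(J/J')$.

Choose an open normal subgroup of $\Gamma'$ that lies in the Frattini subgroup and meets $C$ trivially, and let $\bar\Gamma$ be the quotient. We must find a surjective lift to $\bar\Gamma$ of $G_{F^+}\to\bar\Gamma/C$.

Let $X_0$ be the locus where $\bar\Gamma$ acts freely in a faithful rational representation. Let $X$ be the twist of $X_0/C$ by the given homomorphism. A point of $X$ over a field gives a lift over that field. By Hilbert's Theorem 90, each lift over a completion arises, up to $C$-conjugacy, from a nonempty open set of points.

Apply (MB). Prescribe $\rho_w$ at $w\in\Sigma$, and any lifts at the real places. At auxiliary primes supplied by Chebotarev's theorem, prescribe unramified lifts whose Frobenius elements meet every conjugacy class of $\bar\Gamma$. The resulting lift is surjective. Its inertia at odd primes is finite and is removed by (BC). ∎

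We next recall the obstruction theory. Let $G$ be the Galois group of the maximal extension of $F^+$ unramified outside 2 and infinity. Let $A=B/\varpi^s$, and let $\sigma$ be a polarized representation of $G$ over $A$ lifting $r$. Put $W=\mathrm{ad}\,\sigma$. The trace identifies its Cartier dual $W^*$ with $M_N(A^\vee)(1)$, where $A^\vee$ is the Pontryagin dual.

Suppose that the primes of $Q$ split completely in $F(\mu_{2^s})$. Define
$$\mathrm{Sel}_Q=\{\kappa\in H^1(G,W^*):\ \mathrm{tr}\big(\kappa(\phi_v)\sigma(\phi_v)\big)=0\text{ for all }v\in Q\}.$$

Consider lifting a $Q$-admissible $\rho$ from $B/J$ to $B/J'$. Assume that $I=J/J'$ has square zero, that $I\cong A$, and that $\rho$ reduces to $\sigma$. Choose local lifts of the required shape at $\Sigma$, $Q$ and infinity.

The obstruction to a global lift with these restrictions, up to conjugacy, is a class $o$ in $H^2_c$ of $W$, with compact supports at $2$, $Q$ and infinity. It is natural in $I$ and compatible with base change. By global duality [22, II.3], $o$ is a functional on the classes in $H^1(F^+,W^*)$ unramified at odd primes outside $Q$.

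At $v\in Q$ we may alter the local lift by any cocycle $\phi_v\mapsto X$, $\tau_v\mapsto\eta\sigma(\phi_v)$, with $X\in W$ and $\eta\in A$. The global classes orthogonal to all these cocycles are exactly those in $\mathrm{Sel}_Q$. Hence:

**(O)** If $o$ annihilates $\mathrm{Sel}_Q$, then $\rho$ has a $Q$-admissible lift to $B/J'$.

**Lemma 4.** Suppose that the $A$-span of $\sigma(G_{F_\infty})$ contains $\theta M_N(A)$, where $\theta\in A$. There are constants $q_0,d_0$ such that, for every $m\ge s$, some set $Q$ of at most $q_0$ primes has the following properties.

(i) Each $v\in Q$ splits completely in $F(\mu_{2^m})$.

(ii) The characteristic polynomial of $x(\phi_v)$ has discriminant of valuation at most $d_0$.

(iii) The group $\theta^2\,\mathrm{Sel}_Q$ consists of classes inflated from $\mathrm{Gal}(F(\mu_{2^m})/F^+)$.

*Proof.* Write $G_m$ for the subgroup of $G$ fixing $F(\mu_{2^m})$. For $g\in G_m$, put $\lambda_g(\kappa)=\mathrm{tr}(\kappa(g)\sigma(g))$.

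Suppose that $\lambda_g(\kappa)=0$ for all $g\in G_m$. Then $\partial(g)=\kappa(g)\sigma(g)$ extends to a derivation of $A[G_m]$ with $\mathrm{tr}\,\partial=0$. Choose $a_{il}\in A[G_m]$ with $\sigma(a_{il})=\theta e_{il}$, where the $e_{il}$ are the matrix units.

If $\sigma(a)=0$, then $0=\mathrm{tr}\,\partial(aa_{il})=\theta\,\mathrm{tr}(\partial(a)e_{il})$ for all $i,l$, so $\theta\partial(a)=0$. Apply this to $a=ga_{i1}-\sum_l\sigma(g)_{li}a_{l1}$, multiply on the right by $e_{1i}$, and sum over $i$. With $X=\theta\sum_i\partial(a_{i1})e_{1i}$, the result is
$$\theta^2\partial(g)=X\sigma(g)-\sigma(g)X .$$
So $\theta^2\kappa$ is a coboundary on $G_m$.

By evaluating at $1\in A$, regard the $\lambda_g$ as elements of the finitely generated $A$-module $H^1(G,W^*)^\vee$. Its submodules need a bounded number $q_0$ of generators, because $A/\varpi$ is a discrete valuation ring and $\varpi$ is nilpotent. So at most $q_0$ of the $\lambda_g$ generate the span of all of them. By Nakayama's lemma and Chebotarev's theorem, these $g$ can be replaced by nearby Frobenius elements. This gives (i) and (iii).

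For (ii) we first adjust each $g$. Let $\mathcal K=\ker r\cap G_{F_\infty}$. If $h$ is a $4^s$th power in $\mathcal K$, then $\sigma(h)=1$ and every cocycle vanishes on $h$. Hence $\lambda_{gh}=\lambda_g$. The elements $x(h)$ so obtained include an open subgroup of the 2-adic Lie group $x(\mathcal K)$.

The group $\mathcal K$ is normal in $G_F$ and contains the $N$th powers of inertia elements above 2 in $G_{F_\infty}$. So, by (X4), the identity component $\mathbf K$ of the Zariski closure of $x(\mathcal K)$ contains a maximal torus of $GL_N$. Each coset $x(g)\mathbf K$ therefore contains a component of the normalizer of that torus, and so contains regular semisimple elements.

Hence some $x(gh)$ is regular semisimple. By compactness of $x(G_F)$, we can choose $h$ so that the valuation of the discriminant is bounded independently of $g$. ∎

The inflated classes in (iii) cannot be killed by auxiliary primes. In characteristic 2 we get past them by a quadratic base change.

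**Lemma 5.** Let $\rho$ be admissible over $B/J$, and suppose $J/J'\cong B/\varpi$. After a base change, $\rho$ has an admissible lift to $B/J'$.

*Proof.* Here $A=k[[t]]$ and $\sigma=r$. By (R1) we may take $\theta$ to be a power of $t$, unaffected by harmless base change.

Use Lemma 3 to lift $\rho$ to $B/(\theta^2J+J')$. Let $o_1$ be the obstruction to lifting this further to $B/J'$. With the same local lifts, the obstruction for $\rho$ is $o=\theta^2o_1$.

Now make a harmless quadratic base change, and choose $Q$ by Lemma 4 with $m=1$. Take unramified local lifts at $Q$. If $\kappa\in\mathrm{Sel}_Q$, then $\theta^2\kappa$ is inflated from $H^1(\mathrm{Gal}(F/F^+),(W^*)^{G_F})$. The base change did not alter this group, so $\theta^2\kappa$ is the restriction of a class $\kappa_1$ over the previous field. Therefore
$$\langle\mathrm{res}\,o,\kappa\rangle=\langle\mathrm{res}\,o_1,\mathrm{res}\,\kappa_1\rangle=2\langle o_1,\kappa_1\rangle=0 .$$
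By (O) there is a $Q$-admissible lift. Its inertia at $Q$ is finite and is removed by (BC). ∎

**Proposition 3.** After a base change, $x$ is still ordinarily automorphic, and there are constants $q_0,d_0$ with the following property. For every $j$ there is a $Q$-admissible representation $\rho_j$ over $B/\varpi^jt$, where $|Q|\le q_0$, each $v\in Q$ has $q_v\equiv1\bmod2^j$, and Lemma 4(ii) holds.

*Remark.* The field $F$ does not depend on $j$. This is essential in Section 5.

*Proof.* Use Lemma 3 to lift $\rho_0$ to $B/\varpi t\mathfrak m$. For any further lift, the span of the image of $G_{F_\infty}$ contains $\varpi tM_N$, by Nakayama's lemma. By (X3), modulo $t$ it contains $\varpi^aM_N$ for some $a$. So it contains $\theta M_N$, where $\theta=\varpi^{a+1}$.

Choose $z\in G_F$ with $\varepsilon(z)\ne1$, and let $\nu$ be the valuation of $\theta^3(\varepsilon(z)-1)$. The same $\nu$ serves after any harmless base change.

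Apply Lemma 5 repeatedly to get an admissible lift $\rho_e$ over $B/\varpi^et$, where $e=2\nu+1$. By (PT), a further harmless base change makes $x$ automorphic again. It is ordinarily automorphic, since its components at 2 are local base changes of the earlier ones. We now fix $F$.

Take $A=B/\varpi^{\nu+1}$ and $\sigma=\rho_e\bmod\varpi^{\nu+1}$. Lemma 4 supplies $q_0$ and $d_0$. Given $j>e$, choose $Q$ with $m=j+\nu$.

Multiplication by $\theta$ sends the $G_m$-invariants of $W^*$ into the scalar matrices. On these, the central element $z$ of $\mathrm{Gal}(F(\mu_{2^m})/F^+)$ acts by $\varepsilon(z)$. So $\varepsilon(z)-1$ kills their cohomology, and
$$\varpi^\nu\,\mathrm{Sel}_Q=0 .$$

Suppose we have a $Q$-admissible $\rho_l$ over $B/\varpi^lt$ reducing to $\sigma$, with $e\le l<j$. Local lifts to $B/\varpi^{l+\nu+1}t$ exist. At $Q$ we simply lift $\rho_l(\phi_v)$ and $y_v$; the tame relation holds because $q_v\equiv1\bmod2^m$. Let $o$ be the resulting obstruction.

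The natural map
$$\varpi^ltB/\varpi^{l+\nu+1}tB\longrightarrow\varpi^{l-\nu}tB/\varpi^{l+1}tB$$
is multiplication by $\varpi^\nu$ on $A$, and both ideals have square zero. So the obstruction to lifting $\rho_l\bmod\varpi^{l-\nu}t$ to $B/\varpi^{l+1}t$ is $\varpi^\nu o$. This annihilates $\mathrm{Sel}_Q$, and (O) gives $\rho_{l+1}$. It reduces to $\sigma$, since $l-\nu\ge\nu+1$. ∎

## 5. Proof of Theorem 1.

Enlarge $\mathcal O$ so that it contains the eigenvalues of all elements of $x(G_F)$, and extend scalars in Proposition 3. We now use the definite unitary group with $D=\emptyset$. Fix $b$ so large that $\mathrm{Iw}(b)$ is torsion-free and $x$ occurs at that level.

Given $Q$, let $C_Q$ be the maximal 2-group quotient of $\prod_{v\in Q}(\mathbf F_{q_v}^\times)^N$. At $Q$, take as level the kernel of the map from the Iwahori subgroups to $C_Q$. Put
$$\Lambda=\mathcal O\Big[\Big[\,C_Q\times\prod_{w\in\Sigma}(1+2^b\mathcal O_{F_w})^N\Big]\Big].$$

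By Hida theory [15, §2] (see [6, §5] for $p=2$), the dual $\mathcal M$ of the space of ordinary forms is a finite free $\Lambda$-module. Freeness uses only the triviality of stabilizers. The module $\mathcal M$ carries the unramified Hecke operators and the normalized Iwahori operators $\alpha_{v,i}$, for $v\in Q$ and $1\le i\le N$.

Order the eigenvalues of each $x(\phi_v)$. Evaluation at a primitive eigenform gives a Hecke-equivariant surjection
$$\mathcal M\to\mathcal O. \tag{1}$$
We localize $\mathcal M$ at the corresponding maximal ideal.

The Hecke algebra carries a pseudorepresentation of $G_F$, unramified outside 2 and $Q$, which satisfies three identities.

(H1) It is conjugate self-dual with multiplier $\varepsilon^{1-N}$.

(H2) Let $w\in\Sigma$, and let $I'_w$ be the subgroup of inertia corresponding to $1+2^b\mathcal O_{F_w}$. Let $\Psi_i:I'_w\to\Lambda^\times$ be the universal weight characters. For all $g\in G_F$ and $g_i\in I'_w$,
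$$\mathrm{tr}\big(g\,(g_1-\Psi_1(g_1))\cdots(g_N-\Psi_N(g_N))\big)=0 .$$

(H3) Let $v\in Q$, and let $d_{v,i}\in C_Q$ be the diamond operators corresponding to $\tau_v$. For all integers $a,a'$, the characteristic polynomial of $\phi_v^a\tau_v^{a'}$ is $\prod_i(X-\alpha_{v,i}^a\,d_{v,i}^{a'})$.

These hold as identities of operators. Indeed, at each finite level both sides act by scalars on the contribution of each automorphic representation and weight character, and they agree by local-global compatibility.

Let $P_Q$ be the universal complete local $\Lambda$-algebra carrying such a pseudorepresentation and such elements $\alpha_{v,i}$, with the residual values given by $x$. It acts on $\mathcal M$, and $x$ gives a map $P_Q\to\mathcal O$. Put
$$\Omega_Q=\widehat\Omega_{P_Q/\Lambda}\otimes_x\mathcal O .$$

**Lemma 6.** For the sets $Q$ of Proposition 3, with $j$ large, the length of $\Omega_Q$ is bounded independently of $j$.

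*Proof.* Let $E=\mathrm{Frac}\,\mathcal O$. We first show that $\Omega_\emptyset$ is finite. By irreducibility and (H1), a homomorphism $\Omega_\emptyset\to E$ gives a polarized deformation of $x$ to the dual numbers over $E$, unramified away from 2.

By (H2), this deformation has a filtration whose $i$th quotient is acted on by $I'_w$ through $\chi_i$. The $\chi_i$ are distinct on $I'_w$, so the filtration is stable under $G_{F_w}$. Its Hodge-Tate weights are strictly ordered in the ordinary direction, so the deformation is de Rham.

Its class therefore lies in $H^1_g(F^+,\mathrm{ad}\,x)$, which equals $H^1_f$ by purity [7]. Newton and Thorne [23, Theorem A] prove that this group vanishes when $x$ is automorphic and $x(G_{F_\infty})$ is enormous. The latter holds here, because the regular semisimple elements of $x(G_{F_\infty})$ span $M_N(E)$, by (X3) and the proof of Lemma 4.

Now take a homomorphism $\Omega_Q\to E/\mathcal O$. By [23, Proposition 2.7], after multiplication by a power of $\varpi$ depending only on $x(G_F)$, its pseudorepresentation comes from a cocycle $\kappa$ with values in $M_N(E/\mathcal O)$.

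For $v\in Q$, conjugation by $x(\phi_v)$ multiplies $\kappa(\tau_v)$ by $q_v^{\pm1}$. Also (H3) gives $\mathrm{tr}(x(\phi_v)^a\kappa(\tau_v))=0$ for all $a$. In an eigenbasis for $x(\phi_v)$, the first fact bounds the off-diagonal entries of $\kappa(\tau_v)$, and the second bounds the diagonal entries. So, for large $j$, $\kappa(\tau_v)$ is killed by a power of $\varpi$ depending only on $d_0$ and $N$. By (H1) the same holds at the conjugate prime.

A bounded multiple of our homomorphism thus has a pseudorepresentation unramified at $Q$. A further bounded multiple has constant pseudorepresentation, since $\Omega_\emptyset$ is finite. The variations of the $\alpha_{v,i}$ are then killed by the discriminants. So $\Omega_Q$ has bounded exponent.

Finally, all these pseudorepresentations factor through the maximal pro-2 extension, unramified outside 2, $Q$ and infinity, of a fixed number field. The Galois group of that extension over $F$ has a bounded number of generators, since $|Q|\le q_0$. By [8], $\Omega_Q$ has a bounded number of generators too. ∎

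*End of the proof.* Choose $j$ larger than the bound in Lemma 6. Take $Q$ and $\rho_j$ from Proposition 3.

Adjoin universally to $B/\varpi^j$ the ordered roots $a_{v,i}$ of the characteristic polynomials of the $\rho_j(\phi_v)$. Let $B'$ be the local factor determined by our ordering for $x$. It is finite and free over $B/\varpi^j$. It has a map to $\mathcal O/\varpi^j$ sending $t$ to 0 and the roots to those of $x$.

Make $B'$ a $\Lambda$-algebra by $\Psi_i\mapsto\psi_i$ and $d_{v,i}\mapsto1+y_va_{v,i}$. Then $\rho_j$ and the $a_{v,i}$ satisfy (H1) to (H3). They define a homomorphism $\xi:P_Q\to B'$ lifting $x\bmod\varpi^j$.

Write $P_Q=\Lambda[[X_1,\dots,X_n]]/\mathfrak f$. Choose $f_1,\dots,f_n\in\mathfrak f$ whose gradients at $x$ form a basis of the module of relations of $\Omega_Q$. Their Jacobian determinant at $x$ has valuation equal to the length of $\Omega_Q$, which is less than $j$.

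Since each $f_i$ vanishes at $\xi$, we can write, in $B'[[X_1,\dots,X_n]]$,
$$f_i=\sum_l h_{il}\,\big(X_l-\xi(X_l)\big).$$
Put $h=\det(h_{il})$ and $\mathcal N=\mathcal M\otimes_\Lambda B'$. The $f_i$ kill $\mathcal N$, so by Cramer's rule each $X_l-\xi(X_l)$ kills $h\mathcal N$. In other words, $P_Q$ acts on $h\mathcal N$ through $\xi$.

By (1), $\mathcal N$ surjects onto $\mathcal O/\varpi^j$, and $h$ acts on this quotient by the Jacobian determinant. Hence $h\mathcal N\ne0$. Since $\varpi$ is nilpotent, $h\mathcal N$ contains a nonzero vector $\mathbf v$ killed by $\varpi$.

The module $\mathcal N$ is free over $B/\varpi^j$. Modulo $\varpi$, the $\psi_i$ are unramified and the $y_v$ vanish, so $\Lambda\to B'/\varpi$ factors through $k$. Therefore
$$\mathcal N[\varpi]\cong\mathcal N/\varpi=(\mathcal M/\mathfrak m_\Lambda\mathcal M)\otimes_kB'/\varpi .$$
This is a free $k[[t]]$-module. The ring $P_Q$ acts on it through the endomorphisms of the finite-dimensional $k$-space $\mathcal M/\mathfrak m_\Lambda\mathcal M$.

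For $g\in G_F$, the element $\mathrm{tr}(g)\in P_Q$ acts on $\mathbf v$ by $\mathrm{tr}\,r(g)\in k[[t]]$. So $\mathrm{tr}\,r(g)$ is algebraic over $k$, and hence lies in $k$. By Burnside's theorem, an absolutely irreducible group with finitely many traces is finite. This contradicts (R1). ∎

## 6. Complements.

(1) Theorem 1 also applies when $S$ contains the primes above 2. The proof of Theorem 2(i) then shows that every pseudodeformation ring of $G_{K,S}$, in residue characteristic 2, is finite over the closed subring generated by the coefficients of the characteristic polynomials of inertia elements above 2. For $n=1$ this amounts to the finiteness of ray class groups.

(2) By Theorem 2(i), for $S$ prime to 2, only finitely many semisimple representations $G_{K,S}\to GL_n(\overline{\mathbf Q}_2)$ have a given reduction. Thus counterexamples to Conjecture 1 at $p=2$, if there are any, cannot move in families.

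(3) The last step of Section 5 is where characteristic zero escapes the method. A Hecke algebra of fixed weight has no nonconstant points over $k[[t]]$, but it does have points over $\overline{\mathbf Q}_2$. Nothing here shows that the unramified ones have finite image.
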